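\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}\ }
\newcommand{\step}[1]{\par\smallskip{\it #1}\ }

\title{Taut Nets on the Sphere and the Angles of Mean Convex Polyhedra.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle \tableofcontents

\begin{abstract}
Gromov asked which dihedral angles can be achieved by curve-faced polyhedra with mean convex faces. We answer this in $\R^3$, and in $3$-manifolds with $scal\geq 0$, for every combinatorial type of convex polytope. Given bounds $\alpha_{ij}$ that satisfy the obvious inequalities at the corners,

{\it a mean convex polyhedron with dihedral angles $<\alpha_{ij}$ exists if and only if every assignment of unit vectors $N_i$ to the faces, with $\angle(N_i,N_j)\leq\pi-\alpha_{ij}$ for adjacent faces, has degree zero.}

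Thus the Dirac operator detects all obstructions. Gromov's conjecture that dihedrally extremal polyhedra are convex follows for these types.
\end{abstract}

\section{Setting the Problem.}

A {\it type} is a finite graph $G$ drawn on the $2$-sphere, without loops or multiple edges, whose complementary regions, called {\it cells}, are discs bounded by circuits. The dual graph of every convex $3$-polytope is a type.

A {\it polyhedron of type $G$} in a Riemannian $3$-manifold $X$ is a closed topological ball $P\subset X$ such that

$\bullet$ $\partial P$ carries the cell structure dual to $G$: a {\it face} $F_i$ for each vertex $i$ of $G$, an {\it edge} for each edge $e$, and a {\it corner} for each cell;

$\bullet\bullet$ near each $x\in\partial P$ the set $P$ is given by smooth inequalities $u_i\leq0$, one for each face through $x$, where $F_i=P\cap\{u_i=0\}$ and the covectors $du_i(x)$ span distinct extreme rays of a pointed convex cone.

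These are preconvex polyhedral domains in the sense of \cite{G1}. The corners need not be simple. The {\it exterior angle} along an edge is the angle between the outward normals, that is, $\pi$ minus the dihedral angle. We call $P$ {\it mean convex} if all faces have $mn.curv\geq0$, and {\it strictly} so if $mn.curv>0$.

\subsection{Two Questions of Gromov.}

The following is posed in \cite[\S1.2]{G1}, where it is noted to be open already for $\R^3$.

\head{Combinatorial Mean Curvature Convexity Problem.} {\it Given $G$ and numbers $\alpha_e\in(0,\pi)$, decide whether $X$ contains a mean convex polyhedron of type $G$ whose dihedral angle along each edge $e$ is at most $\alpha_e$.}
\medskip

A mean convex $P\subset\R^3$ is {\it dihedrally extremal} if no mean convex polyhedron of the same type lowers the supremum of the dihedral angle along one edge without raising it along another. In \cite[\S1.6]{G1} Gromov asks which convex polytopes are extremal, [\textbf{CONV}$\Rightarrow$\textbf{DEXT}], and conjectures the converse, [\textbf{DEXT}$\Rightarrow$\textbf{CONV}].

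\subsection{Short Maps and the Realization Theorem.}

Regard $\ell_e=\pi-\alpha_e$ as the length of the edge $e$ of $G$. Inequalities between length vectors are understood edge by edge. Call $\ell$ {\it admissible} if $0<\ell_e<\pi$ and the boundary of each cell has length $<2\pi$.

A {\it short map} $N$ assigns points $N_i\in S^2$ to the vertices of $G$ so that $dist(N_i,N_j)\leq\ell_e$ for each edge $e=ij$. Extend it to the edges by shortest arcs. A closed spherical curve of length $L<2\pi$ lies in a disc of radius $L/4$. So, for admissible $\ell$, the boundary of each cell goes into an open hemisphere, and we fill the cell within the convex hull of this image. The degree of the resulting map $S^2\to S^2$ is the {\it degree} of $N$. It is locally constant in $N$.

An admissible $\ell$ is {\it obstructed} if some short map has non-zero degree, and {\it unobstructed} otherwise. The admissible vectors form an open convex set, in which the obstructed ones are relatively closed. An unobstructed vector stays so when it is decreased.

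\head{Realization Theorem.} {\it For every type $G$ and all $\alpha_e\in(0,\pi)$ the following are equivalent.

\noindent{\rm(a)} $\R^3$ contains a strictly mean convex polyhedron of type $G$ with dihedral angles $<\alpha_e$.

\noindent{\rm(b)} Some Riemannian $3$-manifold contains a mean convex polyhedron $P$ of type $G$, with $scal\geq0$ on $P$ and dihedral angles $\leq\alpha_e$, which is not isometric, face by face, to a convex Euclidean polytope with angles exactly $\alpha_e$.

\noindent{\rm(c)} The vector $\ell=\pi-\alpha$ is admissible and unobstructed.}
\medskip

The implication (a)$\Rightarrow$(b) is trivial. The main one, (c)$\Rightarrow$(a), occupies sections 2--4, and (b)$\Rightarrow$(c) is proved in section 5.

\subsection{Corollaries.}

\head{Solution of the Problem in $\R^3$.} {\it A mean convex polyhedron of type $G$ with dihedral angles $\leq\alpha_e$ exists in $\R^3$ if and only if either {\rm(c)} holds or $\alpha_e$ are the dihedral angles of a convex polytope of type $G$.}
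\medskip

The two cases exclude each other, since the normals of a convex polytope make a short map of degree $\pm1$.

\head{[DEXT$\Rightarrow$CONV].} {\it A dihedrally extremal mean convex polyhedron $P\subset\R^3$ is a convex polytope with flat faces.}
\medskip

Indeed, let $\alpha_e$ be the suprema of the angles of $P$. If $P$ is not a convex polytope, then (b) holds, and (a) lowers all these suprema at once.

\head{Independence of the Ambient Space.} {\it A Riemannian $3$-manifold with $scal\geq0$ contains a mean convex polyhedron of type $G$ with angles $<\alpha_e$ if and only if $\R^3$ does.}
\medskip

One direction is (b)$\Rightarrow$(a). For the other, scale down the polyhedron from (a) and place it in a normal coordinate chart.

\step{Example: Tetrahedra.} Here (c) says that
$$q_\ell(w)=\sum_iw_i^2+2\sum_{i<j}w_iw_j\cos\ell_{ij}>0\quad\mbox{for all non-zero }w\geq0.$$
To see this, note that $|\sum w_iN_i|^2\geq q_\ell(w)$ for short $N$. So positivity confines every short map of $G$, or of one of its triangles, to an open hemisphere, which gives (c). If positivity fails, take the least $t\leq1$ for which $q_{t\ell}$ has a zero $w\geq0$, $w\ne0$, and choose $w$ with minimal support. On this support $q_{t\ell}$ is the Gram matrix of the vertices of a simplex around the origin. A segment or a triangle violates admissibility, and a tetrahedron gives a short map of degree $\pm1$.

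\subsection{Earlier Work and the Idea of the Proof.}

The work on Gromov's problem has concentrated on {\it obstructions}. He treated reflection domains and normal prisms in \cite{G1} and bounded the combinatorial spread of mean convex polyhedra in \cite{G2}. Dihedral rigidity of convex polytopes, which contains [\textbf{CONV}$\Rightarrow$\textbf{DEXT}], was obtained for certain cones and prisms by Li \cite{Li}, and with Dirac operators by Wang, Xie and Yu \cite{WXY1,WXY2}. Brendle \cite{Br} and Brendle--Wang \cite{BW} proved it by smoothing, under restrictions on the angles which Bi \cite{Bi} removed. Section 5 adapts the Brendle--Wang--Bi argument to short maps and contains no new analysis.

On the side of {\it existence} one had convex polytopes and Gromov's surgery at the corners \cite[\S\S1.1, 1.3]{G1}, modeled on \cite{GL}. What we prove is that surgery on convex pieces, possibly unbounded or degenerate ones, produces everything that is not obstructed. The result is a counterpart, for $scal\geq0$, of the theorems of Andreev \cite{An} and Hodgson--Rivin \cite{HR} on hyperbolic polyhedra.

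The idea is to lengthen the edges of $G$ until $G$ can first be wrapped around the unit sphere. At this moment a part $H$ of $G$ is taut. A folding argument shows that $H$ can be taken to lie on the sphere without crossings, and then its tensions are the edge lengths of a convex polytope. The slack parts of $G$ turn out to be unobstructed. They are realized by induction and attached at the corners of this polytope.

Classical ingredients are the spring embeddings of Tutte \cite{Tu,Fl}, the planarity argument used for their spherical version by Lov\'asz and Schrijver \cite{LoS}, and Maxwell's reciprocal figures. Skeleta of convex polytopes are studied as extremal cable frameworks by Winter \cite{Wi}.

Higher dimensions, and domains other than balls, remain open; see section 6.

\section{Tightening Graphs on the Sphere.}

We write $|m(e)|$ for the length of the image of an edge, and $t_{ie}$ for its unit tangent at $m(i)$. Weights $\sigma_e\geq0$, vanishing on edges of length zero, are {\it balanced at $i$} if
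$$\sum_{e\ni i}\sigma_et_{ie}=0.\leqno(1)$$

\subsection{Folding and the Embedding Lemma.}

Let $G^+$ be obtained from $G$ by putting a new vertex in each cell and joining it by {\it spokes} to the vertices of the cell. This is a triangulation without loops or multiple edges, so it is $3$-connected.

Let $\ell$ be obstructed, and give the spokes length $\pi/2$. Then $\ell$ is admissible on $G^+$. A short map of $G$ extends to $G^+$, by sending the new vertices to the centers of suitable hemispheres. A short map of $G^+$ has the same degree as its restriction to $G$, because each cell of $G$ goes into a closed hemisphere.

Fix $\delta>0$ such that $(1+\delta)\ell$ is admissible on $G^+$. For $p\geq2$ let $m_p$ minimize
$$E_p(m)=\sum_e\big(|m(e)|/\ell_e\big)^p$$
on the compact set of $(1+\delta)\ell$-short maps of $G^+$ of non-zero degree. Comparison with an $\ell$-short map gives
$$|m_p(e)|\leq n^{1/p}\ell_e,\leqno(2)$$
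where $n$ is the number of edges. For large $p$ every minimizer is therefore an unconstrained critical point, so (1) holds at all vertices with $\sigma_e=|m_p(e)|^{p-1}/\ell_e^p$. Put $w_e=\sigma_e/\sin|m_p(e)|$, and $w_e=1$ on edges of length zero. These numbers are positive, they depend only on the edge lengths, and
$$\sum_{e=ij}w_e\,m_p(j)\ \mbox{ is proportional to }m_p(i).\leqno(3)$$
Extend $m_p$ to the triangles by linear interpolation followed by radial projection.

\head{Embedding Lemma.} {\it For large $p$ the map $m_p:S^2\to S^2$ is a homeomorphism.}

\step{Proof.} Write $m=m_p$. For a unit vector $a$ let $f(i)=\langle m(i),a\rangle$, extended linearly to the triangles. Let $V_+$ and $V_-$ be the subgraphs spanned by the vertices where $f>0$ and $f<0$. By (3),
$$f(i)=0\ \Longrightarrow\ \sum_{e=ij}w_ef(j)=0.\leqno(4)$$
In particular, a zero of $f$ that has a neighbour in one of $V_\pm$ has neighbours in both.

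\step{Step 1: $V_+$ and $V_-$ are non-empty and connected.} The components of $\{f>0\}$ correspond to those of $V_+$. The degree of $m$ is the sum of the degrees of their maps to the open hemisphere around $a$, so one of them, $U$, has non-zero degree.

Suppose there are others. On all of them compose $m$ with the reflection in $a^\perp$. The new map is continuous and has the degree of $U$. On each triangle it is $m$ followed by a $1$-Lipschitz map, so the triangle still goes into an open hemisphere. Hence straightening the triangles does not change the degree. The new vertex map $m'$ has no longer edges than $m$. It is therefore a minimizer too, with the same edge lengths and the same $w_e$.

Some reflected vertex $j$ has a neighbour $i$ with $f(i)\leq0$. If $f(i)<0$, the edge $ij$ has become strictly shorter. If $f(i)=0$, the sum in (4) has strictly decreased, so it cannot vanish for both $m$ and $m'$. Either way we have a contradiction. The same applies to $-a$.

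\step{Step 2: no triangle is degenerate.} Otherwise some $f$ vanishes at the three vertices of a triangle. By $3$-connectivity, join them to one vertex of $V_+$ by paths that meet only there. On each path take the maximal initial segment on which $f=0$. Each of these three segments is adjacent to $V_+$, to $V_-$, and to a new vertex placed inside the triangle. This is a $K_{3,3}$-minor in a planar graph, which is impossible.

\step{Step 3: there are no folds and no branch points.} Let $ijk$ and $ijl$ be adjacent triangles, and take $a\perp m(i),m(j)$. Suppose that $k,l\in V_+$. Then $i$ and $j$ have neighbours in $V_-$, and a circuit through the edge $ij$ and $V_-$ separates $k$ from $l$. This contradicts Step 1. So $m$ is a branched covering.

At a branch point $i$ take a generic $a\perp m(i)$. Then $f$ changes sign at least four times around $i$, and a circuit through $i$ and $V_+$ separates two vertices of $V_-$, which is again impossible. Thus $m$ is a covering of $S^2$. QED.
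\smallskip

Letting $p\to\infty$ in (2), we see that {\it an obstructed $\ell$ has a short map of degree $\pm1$.}

\subsection{Nets and Convex Polyhedra.}

Let $\Pi$ be either $S^2$ or a strictly convex polygon in an open hemisphere. A {\it net in $\Pi$} is a graph $H$ without isolated vertices, embedded in $\Pi$ with geodesic edges of length $<\pi$, such that

$\bullet$ if $\Pi$ is a polygon, $\partial\Pi$ is a circuit $c_0\subset H$ whose vertices are the corners of $\Pi$ (for $\Pi=S^2$ we put $c_0=\emptyset$);

$\bullet\bullet$ $H\neq c_0$, and the edges outside $c_0$ carry positive weights $\sigma_e$ that are balanced at all vertices outside $c_0$.

We recall the reciprocal figure. Assign points $x_R\in\R^3$ to the components $R$ of $\Pi\setminus H$ so that, across an edge $e$ between $R$ and $R'$, the vector $x_R-x_{R'}$ has length $\sigma_e$, is normal to the plane of $e$, and points toward $R$. This is consistent around each vertex by (1), and globally because $\Pi$ is simply connected.

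The function $h$ equal to $\langle\xi,x_R\rangle$ on the cone over $R$ is continuous and bends strictly convexly across each edge. It is therefore convex on the cone over $\Pi$, and the regions $R$ are its domains of linearity. Consequently {\it the regions $R$ are convex and $H$ is a type.}

Moreover, $h$ is the support function of a convex polyhedral set $Q$ with vertices $x_R$. The normal fan of $Q$ is $H$, up to subdivision of edges. If $\Pi=S^2$, then $Q$ is a polytope, a plane polygon or, when $H$ is a great circle, a segment. Otherwise $Q$ has one infinite edge for each side of $\Pi$.

\subsection{Extracting a Net from a Limit of Embeddings.}

Let $T$ be the triangulated sphere $G^+$, with $\Pi=S^2$. Alternatively, let $T$ be the triangulated disc obtained from it by removing one cell of $G$, with boundary $c_0$, and let $\Pi$ be a polygon.

Let $m_p:T\to\Pi$ be homeomorphisms that send edges to shortest arcs and the vertices of $c_0$ to the corners of $\Pi$. Assume that they converge on the $1$-skeleton to a map $m$ with $|m(e)|<\pi$. Let $\sigma\ne0$ be weights for $m$ on the edges outside $c_0$, balanced at the vertices outside $c_0$.

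\head{Extraction Lemma.} {\it The support of $\sigma$ contains a subgraph $S$ such that, after passing to a subsequence, one of the following holds for $H=S\cup c_0$.

\noindent{\rm(i)} $m$ maps $H$ homeomorphically onto a net in $\Pi$. The components $R$ of $\Pi\setminus m(H)$ correspond bijectively to the cells $D\subset T$ of $H$, with $m(\partial D)=\partial R$, and each compact subset of $R$ lies in $m_p(D)$ for large $p$. In particular, $m(G\setminus D)$ does not meet $R$.

\noindent{\rm(ii)} $\Pi$ is a polygon, and $S$ is a path that joins the ends of an edge of $c_0$ and is mapped homeomorphically onto the corresponding side of $\Pi$.}

\step{Proof.} Among the non-zero balanced weights supported within the support of $\sigma$, take one with minimal support $S$. For a point $x\in S\setminus c_0$, a vertex or not, consider the set of directions in which the edges of $S$ at $x$ leave $m(x)$. By balance, either this set is a pair of opposite directions, and we call $x$ {\it straight}, or it lies in no closed half-circle, and we call $x$ a {\it node}. The vertices of $S\cap c_0$ also count as nodes.

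Let $x\neq y$ in $S\setminus c_0$ have the same image. Under $m_p$ their stars are disjoint connected sets reaching a small circle around this image. In the limit, their sets of directions lie in two closed arcs with disjoint interiors. Both arcs must be half-circles, so $x$ and $y$ are straight and have the same tangent line. Also, a balanced point cannot go to a corner of $\Pi$. Thus {\it a node is the only point of $S$ with its image.}

Suppose that $S$ contains a circuit running monotonically along a great circle. By minimality $S$ is this circuit. It goes around once, being a limit of simple closed curves.

Otherwise, prolong any edge in both directions through straight vertices. We get a {\it strand}, that is, a geodesic path between two nodes. It is embedded by $m$, since it cannot return to the image of its endpoint. If two different strands have interior points with the same image, they run along the same great circle and end at the same nodes. We could then shift weight from one to the other until some edge drops out of the support, contrary to minimality. So $m$ is injective on $S$ in all cases.

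If $m(S)$ meets the interior of a side of $\Pi$, it does so along a strand that covers this side. By minimality $S$ is this strand, and we are in case (ii).

Otherwise $m(H)$ is a net. Let $R$ be one of its regions, with $\partial R=m(c)$. Since $m_p|_c\to m|_c$, winding numbers show that, along a subsequence, one side $D$ of $c$ has the following property: $m_p(D)$ eventually contains any compact subset of $R$ and misses any compact subset of $S^2\setminus\overline R$. As $m(H\setminus c)$ is disjoint from $\overline R$, this $D$ is a cell of $H$. By Euler's formula all cells of $H$ in $T$ are obtained in this way. QED.

\section{Cutting Unobstructed Graphs along Nets.}

If a type $H$ is a subgraph of $G$ and $D$ is a cell of $H$, then $G_D=G\cap\overline D$ is a type. Its cells are those of $G$ inside $D$, together with the exterior of $D$.

\head{Decomposition Theorem.} {\it Let $\ell$ be unobstructed on a type $G$ that is not a circuit. Then there is a type $H\subset G$, which is not the boundary of a cell of $G$, such that

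$\bullet_{net}$ $H$, with its cells, is isomorphic to a net whose edges are longer than $\ell_e$;

$\bullet_{rest}$ $\ell$ is admissible and unobstructed on $G_D$ for every cell $D$ of $H$.}

\subsection{The Taut Part.}

We first find an unobstructed $\ell^*>\ell$, a number $\lambda>1$, and data $m_p,m,\sigma$ as in 2.3, with $\sigma$ supported in $G$, such that
$$|m(e)|\leq\lambda\ell^*_e\mbox{ on }G,\quad|m(e)|=\lambda\ell^*_e\mbox{ where }\sigma_e>0,\quad|m(e)|=\ell^*_e\mbox{ on }c_0.\leqno(5)$$

\step{Case I: some admissible vector $>\ell$ is obstructed.} Let $\ell'$ be the first obstructed point on the segment from $\ell$ to this vector. Then $\ell'>\ell$, and every positive vector $<\ell'$ is unobstructed. Take the homeomorphisms $m_p$ of 2.1 for $\ell'$. Along a subsequence they converge on the $1$-skeleton to an $\ell'$-short map $m$ of non-zero degree. By the choice of $\ell'$, the maximum of $|m(e)|/\ell'_e$ is $1$.

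Normalize the weights $|m_p(e)|^{p-1}/(\ell'_e)^p$ to have sum $1$ and let $\sigma$ be a limit of them. It is balanced, and it is supported on edges with $|m(e)|=\ell'_e$. No spoke carries weight. Indeed, balanced spokes of length $\pi/2$ have outer ends that lie in no open hemisphere, while the boundary of their cell has length $<2\pi$. So (5) holds with $\ell^*=\ell'/\lambda$ for $\lambda>1$ close to $1$.

\step{Case II: all admissible vectors $>\ell$ are unobstructed.} Move along $\ell+s(\pi-\ell)$ until, for the first time, the boundary $c_0$ of some cell has length $2\pi$. Cells have at least three edges, so this happens at a vector $\ell^0$ with $\ell<\ell^0<\pi$.

Place the vertices of $c_0$ around the equator at distances $\ell^0_e$ and raise them to a small latitude $\delta>0$. They span a strictly convex polygon $\Pi$ around the north pole, with sides slightly shorter than $\ell^0_e$. Let $\ell^*$ be given by these sides on $c_0$ and by $(\ell+\ell^0)/2$ elsewhere. Every other cell has an edge outside $c_0$, so its perimeter stays below $2\pi$ by a margin independent of $\delta$. Thus $\ell^*$ is admissible and $>\ell$, hence unobstructed.

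For small $\delta$, {\it this position of $c_0$ has no $\ell^*$-short extension $G\to\Pi$.} Given one, lower the vertices of $c_0$ to latitude $-\delta$. The edges of $c_0$ keep their lengths and the others grow by at most $4\delta$. So the new map is short for an admissible vector $>\ell$. The cell bounded by $c_0$ now covers the south pole once. The vertices of any other cell have latitudes $\geq-\delta$ and lie in a disc of radius $\pi/2-\delta_0$, with $\delta_0>0$ independent of $\delta$. Their convex combinations have norm $\geq\sin\delta_0$ and height $\geq-\sin\delta$, so such a cell misses the south pole when $\delta<\delta_0$. Hence the degree is $\pm1$, a contradiction.

Give the spokes length $\pi$. Let $\lambda$ be the minimum, over all positions in $\Pi$ of the inner vertices of the disc $T$, of $\max_{e\not\subset c_0}|m(e)|/\ell^*_e$. We have just shown that $\lambda>1$. Let $m_p$ minimize $\sum_{e\not\subset c_0}(|m(e)|/\ell^*_e)^p$ over these positions.

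By convexity of $\Pi$, the force (1) at an inner vertex lies in the tangent cone of $\Pi$, so it vanishes by minimality. As in (3), each inner vertex is then a convex combination, with positive coefficients, of all its neighbours in the central projection of $\Pi$ to a plane. We now use the

\step{Tutte--Floater Theorem} \cite{Tu,Fl}. {\it A piecewise linear map of a triangulated disc to the plane is a homeomorphism onto a strictly convex polygon if it sends the boundary vertices in cyclic order to the corners of this polygon, and each inner vertex to a convex combination, with positive coefficients, of the images of its neighbours.}
\smallskip

So the $m_p$ are homeomorphisms. Their maximal ratios lie between $\lambda$ and $n^{1/p}\lambda$, and we pass to limits $m$ and $\sigma$ as in Case I. Spokes have ratio $<1$ and carry no weight. This gives (5).

\step{Proof of $\bullet_{net}$.} Let $H$ be given by the Extraction Lemma. If it is a circuit, we are in Case I and its $\ell'$-length is $2\pi$, so it bounds no cell of $G$. In alternative (i), $\bullet_{net}$ follows from (5).

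In alternative (ii), $H$ consists of three paths with common ends: an edge $e_0\subset c_0$, the rest of $c_0$, and $S$. Push $S$ slightly out of $\Pi$, so that it bounds a strictly convex polygon together with the rest of $c_0$. With the diagonal $e_0$ this is a net isomorphic to $H$, and its edges are still longer than $\ell_e$.

\subsection{The Slack Parts.}

We prove $\bullet_{rest}$ for $\ell^*$, which implies it for $\ell$. If $D$ is a cell of $G$ there is nothing to prove. Otherwise $D\subset T$, and $m$ sends $c=\partial D$ onto a convex curve or, in alternative (ii), possibly onto a doubled side of $\Pi$. By (5) we get $\ell^*(c)<2\pi$, so $\ell^*$ is admissible on $G_D$.

Suppose that $N$ is an $\ell^*$-short map of $G_D$ of non-zero degree. Let $B$ be a closed hemisphere containing $N(c)$. We shall extend $N$ to an $\ell^*$-short map of $G$ that sends all vertices outside $D$ to $B$. Then the whole exterior of $D$ is filled within $B$, so the degree does not change. This contradicts the fact that $\ell^*$ is unobstructed on $G$.

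\step{If $c$ has no edge in $c_0$.} We are in alternative (i), and $m$ stretches $c$ by exactly $\lambda$ onto $\partial R$. Let $Z$ be the spherical cone of radius $\pi/2$ over the circle $\partial R$. It is glued from triangles with two sides $\pi/2$, one over each side of $R$. Its cone angle is $length(\partial R)\leq2\pi$, so $Z$ is an Alexandrov space with curvature $\geq1$. Distances in $Z$ between points of $\partial Z$ equal the distances along $\partial Z$.

The set $S^2\setminus R$ consists of the same triangles, of sectors of radius $\pi/2$ at the corners of $R$, and of the polar set of $R$. Collapse each sector to a radius, using the distance from its corner, and collapse the polar set to the apex. This gives a map $S^2\setminus R\to Z$ that fixes $\partial R$ and does not increase lengths.

Compose it with $m$ and scale by $1/\lambda$. We get an $\ell^*$-short map of $G\setminus D$ to the space $\lambda^{-1}Z$, which identifies $c$ isometrically with its boundary. This space still has curvature $\geq1$. We now use the

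\step{Kirszbraun Theorem} (\cite{LaS}, in the form given in \cite{AKP}). {\it A $1$-Lipschitz map from a subset of a complete Alexandrov space with curvature $\geq1$ into a closed hemisphere of $S^2$ extends to a $1$-Lipschitz map of the whole space to $S^2$.}
\smallskip

Extend $N|_c$ to $\lambda^{-1}Z$ and fold $S^2$ onto $B$ across $\partial B$. The composition is the required extension.

\step{If $c$ has an edge in $c_0$.} Delete the open edges of $c\cap c_0$ from $G\setminus D$ and call the result $G'$. The circuit $c$ falls into paths, some of which may be single vertices. Different paths lie in different components of $G'$. Indeed, for any two deleted edges there is a closed curve, running through $D$ and the cell of $c_0$, that crosses $G$ only at these two edges.

We claim that each such path $\gamma$ is an $\ell^*$-shortest path in $G'$. Let $\beta$ be another simple path in $G'$ with the same ends. By (5), it suffices to show that $|m(\beta)|\geq|m(\gamma)|$.

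In alternative (ii) this holds because $m(\gamma)$ is a shortest arc. In alternative (i), the circuit $\beta\cup(c\setminus\gamma)$ contains an edge common to $D$ and the cell of $c_0$, so it separates the two. Its image is thus a closed curve in $\Pi$ that winds around every point of $R$. By Crofton's formula it is at least as long as the convex curve $\partial R$, and the claim follows.

The distance from the initial point of $\gamma$, truncated at $\ell^*(\gamma)$, now defines a $1$-Lipschitz retraction onto $\gamma$ of the component of $G'$ that contains it. Together these give a $1$-Lipschitz retraction $G\setminus D\to c$, and its composition with $N$ is the required extension. QED.

\section{Building Polyhedra from Nets.}

Call a domain in $\R^3$ with labelled edges {\it good} if its faces have $mn.curv>0$ and its exterior angles along each edge $e$ lie in $(\ell_e,\pi)$.

\subsection{Tubes, Horns and Plugs.}

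This subsection and the next make Gromov's surgery precise in the form we need. Fix $\ell_1,\dots,\ell_k\in(0,\pi)$ with $k\geq3$ and $\sum\ell_j<2\pi$. All domains here have $k$ faces and $k$ edges in cyclic order.

\step{Tubes.} A {\it section} is a compact convex plane domain bounded by $k$ smooth arcs of positive curvature, with exterior angles in $(\ell_j,\pi)$.

Any two sections are joined by a smooth family of sections. Indeed, up to translation a section is given by $k$ disjoint arcs of normal directions, with gaps in $(\ell_j,\pi)$, and by a positive function $r$ on these arcs, the radius of curvature, with $\int r(\theta)e^{i\theta}d\theta=0$. The systems of arcs form a convex set in angular coordinates. Since the gaps are $<\pi$, such an $r$ exists for each system and can locally be chosen to depend smoothly on it. The conditions on $r$ are convex, so the local choices patch together.

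Place a smooth family of sections $K_t$ in the normal planes of a compact embedded smooth arc. {\it For small $s>0$ the tube with cross-sections $sK_t$ is embedded and good,} because after magnification by $1/s$ it is locally $C^2$-close to a cylinder $K_t\times\R$. The bound on $s$ is uniform under small $C^2$-perturbations of the family.

\step{Horns and Funnels.} A {\it round cone} is a good cone over a region $W\subset S^2$ that is an intersection of $k$ discs of radii $<\pi/2$, each contributing one side. Take an interior point of $W$ as the north pole. Let $K$ be the stereographic image of $W$ in the tangent plane at this pole. It is a section.

For $0<\tau\leq1$ let $W_\tau$ be the region with image $\tau K$. The dilation preserves angles and sends each of the $k$ discs to a smaller disc. So the cone over $W_\tau$ is a round cone too. Fix $s>0$, and let $\tau(r)$ pass between $1$ and $s$, in either direction, slowly enough as a function of $\log r$. Then the domain
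$$\{r\xi:\ \xi\in W_{\tau(r)}\}$$
is good, since on each rescaled annulus it is $C^2$-close to a member of a compact family of good cones.

The cone over $W_s$ has horizontal cross-sections $szK_s$ at height $z$, where $K_s\to K$ smoothly as $s\to0$. Over $1\leq z\leq2$, interpolate through sections between $zK_s$ near one end and the constant $K$ near the other. For small $s$ the corresponding tube is good, and we continue it by the cylinder over $sK$. The two choices of direction give two good domains:

$\bullet$ a {\it horn}, which outside a compact set consists of the cone over $W$ and a half-cylinder pointing south, away from the cone;

$\bullet$ a {\it funnel}, which equals the cone over $W$ near the apex and a half-cylinder pointing north far from it.

Cutting a funnel across its cylindrical part and doubling it gives a good {\it spindle} with two conical tips. Round cones exist for the given $\ell_j$: bulge the sides of a small polygon with exterior angles in $(\ell_j,\pi)$.

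\step{Plugs.} {\it A half-cylinder over a section $K$ can be closed up to a good domain with one corner satisfying condition $\bullet\bullet$ of section 1.} Choose horizontal unit vectors $n_j$ going once around the circle, with consecutive angles in $(\ell_j,\pi)$. For small $\varepsilon$ take the intersection of the balls
$$\langle n_j,x\rangle+\varepsilon(|x|^2-z)\leq0.$$
It has such a corner at the origin, and its horizontal slices for $0<z\leq1/2$ are sections. Keep them for $z\leq1/4$, continue them by a smooth family to the constant $K$, and contract horizontally by a small $s$. Above $z=1/4$ we get a good tube. Below it the faces lie on ellipsoids, and the angles are uniformly close to those of the slices. Finally, rescale by $1/s$.

\subsection{Surgery of Models.}

A {\it model} of $(G,\ell)$ is defined like a good polyhedron of type $G$ in $\R^3$, except that near each corner it coincides with a round cone.

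\head{Surgery Lemma.} {\it {\rm(1)} Let a circuit $c$ divide $G$ into types $G_1$ and $G_2$. If both have models, so does $G$.

\noindent{\rm(2)} If $(G,\ell)$ has a model, then $\R^3$ contains a good polyhedron of type $G$.}

\step{Proof.} (1) Place the two models disjointly, reflecting one if necessary to match the cyclic orders at the two corners that correspond to $c$. Join these corners by a smooth embedded arc in the complement, which leaves each of them along its southern ray. Replace the two cones by horns, scaled so that their cylinders have cross-sections $sK$ and $sK'$. This alters the models only within distance $O(s)$ of the corners. Connect the cylinders by a tube along the arc, using a family from $K$ to $K'$ that is constant near its ends. For small $s$ the result is an embedded good ball of type $G$.

(2) At each corner insert a sufficiently small horn and close it with a plug. QED.

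\subsection{Inflating the Reciprocal Figure.}

\head{Inflation Lemma.} {\it If $H$ is a net whose edges are longer than $\ell_e$, then $(H,\ell)$ has a model.}

\step{Proof.} If $H$ is a great circle, take a spindle. Otherwise, by balance, no region $R$ is a hemisphere, and the cone over each $R$ is generated by the vertices $n_i$ of $H$ on $\partial R$. So the set $Q$ of 2.2 is
$$Q=\{g\leq0\},\qquad g=\max_ig_i,\qquad g_i(x)=\langle n_i,x\rangle-h(n_i).$$
We shall inflate $Q$ while keeping its vertices fixed. This curves the faces, and it opens up those sets $Q\cap\{g_i=0\}$ that are mere edges.

\step{The inflating function.} Let $\rho(x)$ be the distance to the set of vertices of $Q$. For each vertex $x_R$ choose $a_R$ such that
$$\psi_R(x)=\langle a_R,x-x_R\rangle+|x-x_R|\leq-|x-x_R|\quad\mbox{on }Q.$$
If $Q$ is unbounded, put the origin at a vertex $x_{R_0}$ and add the function $\psi_\infty=\delta\psi_{R_0}-1$. Here $\delta>0$ is so small that $\psi_\infty$ exceeds all $\psi_R$ by at least $1$ far out in a conical neighbourhood of $Q$.

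Let $\phi$ be a regularized maximum of these functions. That is, we apply to them a smooth convex function whose partial derivatives are non-negative with sum $1$, which is uniformly close to the maximum, and which equals it unless the two largest arguments nearly coincide. Then

$\bullet$ $\phi$ is convex, Lipschitz, and smooth away from the vertices, where its Hessian has positive trace on every $2$-plane;

$\bullet$ $\phi=\psi_R$ near $x_R$, and $\phi\leq-\delta_1\rho$ on $Q$ for some $\delta_1>0$.

For small $\varepsilon>0$ consider the convex set
$$Q_\varepsilon=\{g+\varepsilon\phi\leq0\}.$$
The surfaces $g_i+\varepsilon\phi=0$ have positive mean curvature, and their normals are $n_i+O(\varepsilon)$. So wherever two of them with adjacent indices meet, the exterior angle lies in $(\ell_e,\pi)$. Near $x_R$ the set $Q_\varepsilon$ is the cone over the intersection of the discs $\langle n_i+\varepsilon a_R,\xi\rangle\leq-\varepsilon$ with $n_i\in\partial R$, and these have radii $<\pi/2$.

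\step{The combinatorics of $Q_\varepsilon$.} Since $dist(x,Q)\leq C\max(g(x),0)$, we have $dist(x,Q)=O(\varepsilon\rho(x))$ on $Q_\varepsilon$. Hence $\phi<0$ on $Q_\varepsilon$ away from the vertices, and at any other boundary point $x$
$$0<g(x)=O(\varepsilon\rho(x)).$$
Let $I$ be the set of indices with $g_i(x)=g(x)$. For small $\varepsilon$ all $g_i$ with $i\in I$ vanish on a common edge $E$ of $Q$. To see this, take a sequence of such points with $\varepsilon\to0$ and fixed $I$. A subsequence tends to a non-vertex point of $Q$, or to a vertex along a direction of its tangent cone, or to infinity along a recession direction. In each case the limit exhibits such an edge; in the last one, the $n_i$ lie on one side of $\Pi$.

The vertices of $H$ on the normal arc of $E$ form a path along a great circle, of length $\leq\pi$. For them $g_i(x)=\langle n_i,y\rangle$, where $y$ is the normal displacement of $x$ from the line of $E$. A positive maximum of these functions is attained once, or twice. In the second case the two vertices are consecutive and $y$ points along their unit bisector $b$.

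Conversely, fix two consecutive vertices $n_i,n_j$ on this arc. For each point $q$ on the line of $E$, the equation
$$t\langle n_i,b\rangle+\varepsilon\phi(q+tb)=0$$
has a unique solution $t=O(\varepsilon\rho(q))$. If $q\notin E$, the point $q+tb$ is too far from $Q$ to lie in $Q_\varepsilon$. If $q$ is interior to $E$, then $t>0$, while the functions $g_l$ that do not vanish on $E$ satisfy $g_l(q)\leq-const\cdot\rho(q)$. So $q+tb\in\partial Q_\varepsilon$.

Thus $Q_\varepsilon$ has exactly one smooth edge for each edge of $H$, with the same ends as the corresponding $E$, and it has no other edges. At $x_R$ these edges correspond to those of the circuit $\partial R$. Consecutive ones share a face, so they come in the cyclic order of $\partial R$; the same holds at infinity for $c_0$. The graph of edges is connected, so the faces are discs, and the cell structure is dual to $H$. If $Q$ is bounded, $Q_\varepsilon$ is a model.

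\step{Closing the infinite end.} If $Q$ is unbounded, far out $Q_\varepsilon$ is given by
$$\langle n_i+\varepsilon\delta a_{R_0},x\rangle+\varepsilon\delta|x|\leq const_i,\qquad i\in c_0.$$
Cut off the constants on the right in the annulus $r\leq|x|\leq2r$, for a very large $r$. This changes the normals by $O(1/r)$. It changes the mean curvatures, which are of order $\varepsilon\delta/r$, by $O(1/r^2)$. So the domain stays good, and it is a round cone far out. Continue it by a large funnel over this cone, and close it with the mirror image of the funnel in a distant plane across its cylinder. QED.

\subsection{Proof of (c)$\Rightarrow$(a).}

We show, by induction on the number of cells, that every unobstructed $(G,\ell)$ has a model. If $G$ is a circuit, take a spindle.

Otherwise let $H$ be given by the Decomposition Theorem. It has a model by $\bullet_{net}$ and the Inflation Lemma. The exterior of each cell $D$ of $H$ contains at least two cells of $G$. So $G_D$ has fewer cells than $G$, and it has a model by $\bullet_{rest}$ and induction. Attach these to the model of $H$ one at a time, by part (1) of the Surgery Lemma.

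Part (2) turns the resulting model into the polyhedron required in (a). QED.

\section{The Dirac Obstruction.}

We prove (b)$\Rightarrow$(c), following \cite{Br,BW} and, at the corners, \cite{Bi}. Let $P$ be mean convex, with $scal\geq0$ and exterior angles $\geq\ell_e$. The normals at a corner span a strictly convex spherical polygon, so $\ell$ is admissible.

Suppose that $\ell$ is obstructed. By 2.1 there is a short map $N$ of degree one, after a reflection if necessary. We show that $P$ is then a convex polytope with exterior angles $\ell_e$. The analytic input is the following, where $\|\cdot\|_{tr}$ is the sum of the singular values.

\step{Spinor Theorem} (\cite[\S2]{Br}; see also \cite[\S3.1]{Bi}). {\it Let $\Omega$ be a Riemannian manifold diffeomorphic to the closed $3$-ball, with spinor bundle $\mathbb S$, Clifford multiplication $cl$ and outward normal $\nu$. Let $cl_0$ be the Clifford action of $\R^3$ on $\mathbb C^2$, of the appropriate sign. For every smooth map $\eta:\partial\Omega\to S^2$ of degree one there is a non-zero smooth section $A$ of $Hom(\mathbb C^2,\mathbb S)$ with $cl(\nu)A=A\,cl_0(\eta)$ on $\partial\Omega$ and}
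$$\int_\Omega|\nabla A|^2+\frac14\int_\Omega scal\,|A|^2\leq\frac12\int_{\partial\Omega}\big(\|d\eta\|_{tr}-mn.curv\big)_+|A|^2.\leqno(6)$$

\subsection{Rounding the Edges.}

By a partition of unity, take the functions $u_i$ to be defined on all of $P$ and negative off $F_i$. Let $\Phi$ be smooth and convex, zero on $(-\infty,-2]$, strictly increasing afterwards, with $\Phi(0)=1$. For large $k$ put
$$P_k=\Big\{x\in P:\ \sum_i\Phi(ku_i(x))\leq1\Big\}.$$
Constants $C$ below do not depend on $k$.

Call $i$ {\it active} at $x$ if $u_i(x)>-2/k$. By condition $\bullet\bullet$ of section 1, outside the $C/k$-neighbourhood of the corners at most two indices are active. If there are two, they are adjacent and $x$ is within $C/k$ of their edge. In particular $P_k=P$ outside the $C/k$-neighbourhood of the edges.

The same condition gives a vector field $V$ with $Vu_i>0$ on $F_i$ for all $i$. The normal $\nu$ of $\partial P_k$ is a positive combination of the active $\nu_i=\nabla u_i/|\nabla u_i|$, so $\partial P_k$ is uniformly transversal to $V$. Hence the $P_k$ are smooth balls with uniformly Lipschitz boundaries. They have uniform Sobolev and trace inequalities, and the area of $\partial P_k$ in a ball of radius $r$ is at most $Cr^2$.

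Differentiating the defining function twice, we see that the second fundamental form of $\partial P_k$ is $B+O(1)$. Here $B$ comes from the terms $\Phi''du_i\otimes du_i$ and satisfies $0\leq B\leq Ck$. So $mn.curv=trace\,B+O(1)$.

Away from the corners define $\zeta:\partial P_k\to S^2$ as follows. Where only $i$ is active, $\zeta=N_i$. Near an edge $e=ij$, the normal $\nu$ lies on the arc from $\nu_i$ to $\nu_j$, whose length is $\vartheta\geq\ell_e-C/k$. Let $s$ be the angle from $\nu_i$ to $\nu$, and let $\zeta$ lie at the fraction $s/\vartheta$ of the arc from $N_i$ to $N_j$. This map is smooth and has rank $\leq1$. Since $|ds|\leq trace\,B+C$,
$$\|d\zeta\|_{tr}\leq\frac{\ell_e}{\vartheta}\,trace\,B+C\leq mn.curv+C.$$

Near a corner $v$, the values of $\zeta$ lie in an open hemisphere with some center $q_v$. Let $r$ be the distance to $v$. Take a smooth cutoff $\tau(r)$, equal to $0$ for $r\leq k^{-1/2}$ and to $1$ for $r\geq k^{-1/4}$, with $|\tau'|\leq C/(r\log k)$. Let $\eta$ lie at the fraction $\tau$ of the arc from $q_v$ to $\zeta$. For fixed $\tau$ this contraction of the hemisphere is $1$-Lipschitz, so $\|d\eta\|_{tr}\leq\|d\zeta\|_{tr}+C|d\tau|$.

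We get a smooth map $\eta:\partial P_k\to S^2$, which has the degree of $N$. The error $(\|d\eta\|_{tr}-mn.curv)_+$ is at most $C|d\tau|$ plus a bounded function supported on a set of area $O(1/k)$. Since $\int|d\tau|^2\leq C/\log k$, {\it the error tends to zero in $L^2(\partial P_k)$.}

\subsection{The Limit Spinor.}

Let $A_k$ be given by the Spinor Theorem, with $\int_{P_k}|A_k|^2=1$. By (6) and the trace inequality $W^{1,2}(P_k)\to L^4(\partial P_k)$,
$$\int|\nabla A_k|^2\leq o(1)\Big(1+\int|\nabla A_k|^2\Big).$$
So $\nabla A_k\to0$ in $L^2$. By the Sobolev inequality no mass concentrates at the edges. A subsequence therefore converges away from the edges to a non-zero parallel section $A$, with $cl(\nu_i)A=A\,cl_0(N_i)$ on $F_i$.

The constant matrix $A^*A$ commutes with all $cl_0(N_i)$. The $N_i$ span $\R^3$, as the degree is non-zero, so $A$ is a multiple of an isometry. For $\xi\in\R^3$, the endomorphism $A\,cl_0(\xi)A^{-1}$ is then Clifford multiplication by a parallel vector field of length $|\xi|$. For $\xi=N_i$ this field equals $\nu_i$ on $F_i$.

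These fields integrate to a local isometry $P\to\R^3$ that sends $F_i$ into a plane with outward normal $N_i$. Thus $P$ is locally convex, and its shortest paths go to straight segments. So the map is injective, and its image is a convex polytope. The exterior angles of this polytope are $dist(N_i,N_j)\leq\ell_e$, hence equal to $\ell_e$. This is the case excluded in (b), and the Realization Theorem is proved. QED.

\section{Further Problems.}

\step{Handlebodies.} Suppose that a handlebody with a pattern of faces is cut into balls by disjoint discs, each crossing edges of total length $<2\pi$. Collapse the discs to corners. If the resulting patterns are unobstructed types, the tubes of 4.2 reassemble their models into a strictly mean convex handlebody. Do all strictly realizable angles arise in this way, once graphs with loops and multiple edges are allowed? Least area meridian discs suggest that they do.

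\step{Higher Dimensions.} Two steps above use dimension three: planarity in 2.1 and 2.3, and the reciprocal figure in 2.2. For $n\geq4$, a balanced geodesic graph in $S^{n-1}$ need not come from a convex polytope. Are there then obstructions that short maps to $S^{n-1}$ miss? If so, are they detected by Dirac operators twisted with bundles of higher rank?

\step{Negative Curvature.} Is every admissible $\ell$ realized by a mean convex polyhedron in hyperbolic $3$-space?

\end{document}
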